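\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\rr}{\mathbf{r}}
\newcommand{\Bad}{\mathbf{Bad}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\hgt}{\operatorname{ht}}

\title{Bounded orbits in uncountably many directions}
\author{Claude}
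\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For any countable family of weights, the vectors that are badly approximable with respect to all of them are known to form a set of full dimension. We prove that countability is the exact threshold in the plane: the set of pairs that are badly approximable for uncountably many weights, which may depend on the pair, has packing dimension zero. This contains the theorem of Einsiedler, Katok and Lindenstrauss on the exceptions to Littlewood's conjecture. The same result holds in $\RR^d$ when $d+1$ is prime. We also obtain versions for every $d$, and for quotients of products of $\SL_2(\RR)$ by Hilbert modular groups. The proof uses no classification of invariant measures.
\end{abstract}

\maketitle

\section{Introduction}
Let $d\ge2$. A \emph{weight} is a vector $\rr=(r_1,\dots,r_d)$ of positive numbers with sum $1$. For $x\in\RR^d$ put
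$$c_\rr(x)=\inf_{q\in\NN}\ \max_{1\le l\le d}\ q^{r_l}\operatorname{dist}(qx_l,\ZZ),$$
and let $\Bad(\rr)=\{x:c_\rr(x)>0\}$ be the set of $\rr$-badly approximable vectors. Our main result shows that, apart from a very small set of exceptions, no vector is badly approximable for more than countably many weights.

\begin{theorem}\label{main}
Suppose that $d+1$ is prime, for instance $d=2$. There is a set $Z\subset\RR^d$ of packing dimension zero such that, for every $x\notin Z$ and every weight $\rr$,
$$\lim_{\rr'\to\rr,\ \rr'\ne\rr}c_{\rr'}(x)=0.$$
In particular, each $x\notin Z$ belongs to $\Bad(\rr)$ for at most countably many $\rr$.
\end{theorem}

Each $\Bad(\rr)$ is hyperplane absolute winning \cite{BNY}, so countable intersections of these sets have full Hausdorff dimension. Thus, when $d+1$ is prime, an arbitrary set $\mathcal R$ of weights satisfies
\begin{equation}\label{dichotomy}
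\dim\bigcap_{\rr\in\mathcal R}\Bad(\rr)=\begin{cases}d&\text{if $\mathcal R$ is countable,}\\0&\text{if $\mathcal R$ is uncountable.}\end{cases}
\end{equation}
Here the empty set has dimension zero. For general $d$ we prove the following.

\begin{theorem}\label{alld}
Let $p$ be the least prime factor of $d+1$. For all $x\in\RR^d$ outside a set of packing dimension zero, the set $\{\rr:x\in\Bad(\rr)\}$ is contained in a countable union of affine subspaces of dimension $(d+1)/p-1$.
\end{theorem}

The method also applies in the setting of An, Ghosh, Guan and Ly \cite{AGGL}. Let $K$ be a totally real field of degree $d$. Their set $\Bad(K,\rr)\subset\RR^d$ of $(K,\rr)$-badly approximable vectors parametrizes the bounded trajectories of a diagonal flow on $\SL_2(\RR)^d/\SL_2(\cO_K)$; see \S\ref{S:2}. Call $\rr$ \emph{generic} if its entries are distinct and no sum $\pm r_1\pm\dots\pm r_d$ vanishes. For $d=2$ this excludes only $(\frac12,\frac12)$.

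\begin{theorem}\label{fields}
The set of $x\in\RR^d$ that belong to $\Bad(K,\rr)$ for uncountably many generic weights $\rr$ has packing dimension zero. If $d=2$, the set of points of $\SL_2(\RR)^2/\SL_2(\cO_K)$ that have bounded orbits under uncountably many diagonal one parameter subgroups has Hausdorff and packing dimension $2$.
\end{theorem}

The number $2$ is the dimension of a single compact orbit of the diagonal group. For any countable family of such subgroups, the points with all orbits bounded form a set of dimension $6$, by \cite[Theorem 1.1]{AGGL}.

The interest in these intersections comes from Littlewood's conjecture, which asserts that $\inf_q q\operatorname{dist}(qx_1,\ZZ)\operatorname{dist}(qx_2,\ZZ)=0$ for all $x\in\RR^2$. If this infimum equals $c>0$, then $c_\rr(x)\ge\sqrt c$ for every $\rr$. Earlier work has dealt with the two extreme kinds of families of weights.
\begin{enumerate}
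\item \emph{Countable families.} Schmidt's conjecture that two of the sets $\Bad(\rr)\subset\RR^2$ intersect was proved by Badziahin, Pollington and Velani \cite{BPV}. Arbitrary countable families and higher dimensions were treated, among others, by An \cite{An}, Beresnevich \cite{Be}, and Beresnevich, Nesharim and Yang \cite{BNY}. An, Guan and Kleinbock \cite{AGK} conjectured that the bounded orbits of any Ad-diagonalizable flow on a finite volume homogeneous space form a hyperplane absolute winning set, and proved this on $\SL_3(\RR)/\SL_3(\ZZ)$. Products of $\SL_2(\RR)$ were handled in \cite{AGGL}, and C.~Wu \cite{CWu} has recently settled the conjecture in general.
\item \emph{Families with interior.} Einsiedler, Katok and Lindenstrauss \cite{EKL} showed that the exceptions to Littlewood's conjecture have dimension zero. Their argument applies to orbits that are bounded on an open cone in the diagonal group $A$. One averages over the cone and appeals to the classification of $A$-invariant measures of positive entropy. For products of $\SL_2(\RR)$ such a classification is due to Lindenstrauss \cite{Li}.
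\end{enumerate}
The rays belonging to a convergent sequence of weights, or to a Cantor set of measure zero, occupy a part of $A$ of density zero. Averages over $A$ do not detect them, and we know of no earlier result that gives dimension zero for general families of this kind. We show that the constraints imposed by different rays accumulate, however sparse the rays are. In spirit this is close to Furstenberg's conjecture on intersections of $\times2$ and $\times3$ invariant sets \cite{Fu}, proved by Shmerkin \cite{Sh} and M.~Wu \cite{MWu}, although we do not use their methods.

Here is the idea. A set of positive dimension that is bounded along infinitely many rays gives rise to a stationary random tree, together with one lattice $y_i$ for each ray. Changing a branch of the tree moves all the $y_i$ by the same unipotent element. We show that two of the $y_i$ are exponentially unlikely to remain close under such moves. Consequently their limiting distribution, conditioned on the tree, contains many nearby points that drift apart. The drift produces a bounded unipotent orbit of a kind that Minkowski's theorem rules out.

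Several ingredients have well known origins. The stationary tree is a variant of a construction of Furstenberg \cite{Fu}. Polynomial drift goes back to Ratner \cite{Ra}. Its use along fractal subsets of leaves is the low entropy method of \cite{Li,EKL,EL}, and Lemma \ref{subspace} follows an argument from \cite{EL}. Resampling the past with the help of a reverse martingale is taken from Benoist and Quint \cite{BQ}. Lemma \ref{apart} is a quantitative form of the linearization technique of Dani and Margulis \cite{DM}.

In \S\ref{S:2} we fix notation and prove two lemmas on lattices. In \S\ref{S:3} we treat the special case in which the weights are essentially independent of the point, assuming a covering estimate. That estimate is the core of the paper and is proved in \S\ref{S:4}. The three theorems are deduced in \S\ref{S:5}. Some comments on their scope are in order.
\begin{enumerate}
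\item We do not prove that $Z$ can be taken empty. For $d=2$ that would imply Littlewood's conjecture.
\item The subspaces in Theorem \ref{alld} arise from units in number fields whose degree is a proper divisor of $d+1$; see Lemma \ref{exact}. We do not know whether \eqref{dichotomy} holds for composite $d+1$.
\item The word ``generic'' cannot simply be deleted from Theorem \ref{fields}; see Remark \ref{example}.
\item The proof is ineffective. It gives no bound on the number $N$ of weights in Proposition \ref{special}.
\end{enumerate}

\section{Preliminaries on lattices}\label{S:2}

\subsection{The two settings}
We treat the following situations together. In both, $X$ is a $G$-orbit of lattices in $\R^n:=\RR^{n}$, and $\|\cdot\|$ denotes the Euclidean norm or the corresponding operator norm.

\smallskip\noindent\textbf{(I)} Here $n=d+1$, $G=\SL_n(\RR)$, $X=G\ZZ^n$, and
$$Y(\rr)=\diag(r_1,\dots,r_d,-1),\qquad u(x)=\begin{pmatrix}I_d&x\\0&1\end{pmatrix},\qquad\lambda_l(\rr)=1+r_l.$$

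\noindent\textbf{(II)} Here $n=2d$, the group $G=\SL_2(\RR)^d$ acts on $(\RR^2)^d$, and $X\cong G/\SL_2(\cO_K)$ is the orbit of the lattice $\cO_K^2$. We put
$$Y(\rr)=\big(\diag(r_l,-r_l)\big)_l,\qquad u(x)=\left(\begin{pmatrix}1&x_l\\0&1\end{pmatrix}\right)_l,\qquad\lambda_l(\rr)=2r_l.$$
A vector is written $v=(v_l)_l$ with $v_l=(p_l,q_l)$, and its \emph{height} is $\hgt(v)=\prod_l\|v_l\|$. Each $\Lambda\in X$ is an $\cO_K$-module. For $v,v'\in\Lambda$, the numbers $\det(v_l,v'_l)$ are the conjugates of an element of $\cO_K$.

\smallskip
In both settings let $g^\rr_t=\exp(tY(\rr))$, so that
$$g^\rr_tu(x)g^\rr_{-t}=u\big((e^{\lambda_l(\rr)t}x_l)_l\big).$$
The lattices in a compact subset of $X$ have bases of bounded length. Their nonzero vectors have length bounded below, and in (II) also height bounded below. By \cite[Proposition 3.4]{AGGL}, $x\in\Bad(K,\rr)$ if and only if $\{g_t^\rr u(x)\cO_K^2:t\ge0\}$ is bounded.

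\begin{definition}\label{admissible}
In (I), two distinct weights $\rr,\rr'$ are \emph{resonant} if there are a real number $c>0$ and an integer $q\ge2$ such that $q$ divides the multiplicity of every eigenvalue of $Y(\rr)-cY(\rr')$. A sequence $(\rr_i)$ of distinct weights converging to a weight $\rr_\infty$ is \emph{admissible} if, in (I), no two of its terms are resonant, and if, in (II), $\rr_\infty$ is generic.
\end{definition}

If $d+1$ is prime, there are no resonant pairs. Indeed, $q$ would equal $n$, so the traceless matrix $Y(\rr)-cY(\rr')$ would vanish, forcing $\rr=\rr'$.

\subsection{Two consequences of recurrence}
In this subsection $\rr$ is a weight, assumed generic in (II).

\begin{lemma}\label{irrational}
Let $H\subset\RR^n$ be a $Y(\rr)$-invariant hyperplane in {\rm(I)}, or a hyperplane $\{q_l=0\}$ in {\rm(II)}. If $\nu$ is a probability measure on $X$ invariant under $g^\rr_\tau$ for some $\tau>0$, then $\Lambda\cap H=\{0\}$ for $\nu$-almost every $\Lambda$.
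\end{lemma}

\begin{proof}
On the invariant set where $\Lambda\cap H\ne\{0\}$, let $\phi(\Lambda)$ be the covolume of $\Lambda\cap H$ in its span. Then $\phi(g_t^\rr\Lambda)^2$ is a positive combination of exponentials $e^{2\gamma t}$. In (I), each $\gamma$ is the sum of a nonempty proper subfamily of $r_1,\dots,r_d,-1$. In (II), $\Lambda\cap H$ is an $\cO_K$-module of rank one. Hence $\phi(g_t^\rr\Lambda)$ is proportional to $\hgt(g_t^\rr v)$ for any nonzero $v\in\Lambda\cap H$, and each $\gamma$ has the form $\sum\pm r_l$. In either case $\gamma\ne0$, so $\phi(g_t^\rr\Lambda)$ tends to $0$ or $\infty$ as $t\to\infty$. By Poincar\'e recurrence this can only happen on a null set.
\end{proof}

In (I), let $\cC$ be the set of nilpotent matrices that preserve $\RR^d\times\{0\}$ and have rank at most one on it. In (II), let $\cC=\{u(x)-1:x\in\RR^d\}$. This is a closed cone, invariant under conjugation by $g^\rr_t$. Moreover,
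\begin{equation}\label{cone}
g_k\to1\text{ in }G\quad\text{and}\quad u(x_k)(g_k-1)u(-x_k)\to W\qquad\Longrightarrow\qquad W\in\cC.
\end{equation}
To see this, note that $W$ is nilpotent, since the eigenvalues of $g_k-1$ tend to zero. In (I), the restriction of $u(x_k)(g_k-1)u(-x_k)$ to $\RR^d\times\{0\}$ differs from that of $g_k-1$ by a map with values in the line spanned by $(x_k,0)$. In (II), the conjugation does not change the lower left entry of any block.

\begin{lemma}\label{nounip}
Let $Q\subset X$ be compact and invariant under $\{g_t^\rr:t\in\RR\}$. There is $\rho>0$ such that no nonempty subset of $Q$ is invariant under an element $1+W$ with $W\in\cC$ and $0<\|W\|\le\rho$.
\end{lemma}

\begin{proof}
Otherwise there are nonzero $W_k\to0$ in $\cC$ and lattices $\Lambda_k$ with $(1+W_k)^\ZZ\Lambda_k\subset Q$. A limit point $W\in\cC$ of $W_k/\|W_k\|$ then has the property that
$$Q_W=\{\Lambda:\exp(\RR W)\Lambda\subset Q\}\ne\emptyset.$$
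This property passes to the limit, as $t\to\infty$, of the normalized conjugates $g^\rr_tWg^\rr_{-t}$. So we may assume that $W$ is an eigenvector for conjugation by the flow.

Such a $W$ has rank one. In (I), its last row vanishes. The other entries of its last column have exponents $1+r_l>1$, while those of its upper left $d\times d$ block have exponents $r_l-r_{l'}<1$. So $W$ is supported on only one of these two parts. In (II), the $r_l$ are distinct, so $W$ is supported on a single block.

Write $Wv=f(v)b$, where $f$ is a linear form and $b\in\RR^n$. By Minkowski's theorem every lattice has nonzero vectors $v$ arbitrarily close to the line $\RR b$. Since $\exp(sW)v=v+sf(v)b$, for $\Lambda\in Q_W$ all those close enough to the line satisfy $f(v)=0$. But $Q_W$ is compact and invariant under the flow, so it carries an invariant probability measure. This contradicts Lemma \ref{irrational} with $H=\ker f$.
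\end{proof}

\section{A special case}\label{S:3}
Call an admissible sequence $(\rr_i)$ \emph{regular} if each ratio $\lambda_l(\rr_i)/\lambda_{l'}(\rr_i)$ is either constant in $i$, or strictly monotone and never equal to $1$. In (II) we also require all terms to be generic. Every admissible sequence has a regular subsequence. We fix a regular sequence in this section and the next.

The constant ratios divide $\{1,\dots,d\}$ into \emph{classes}. For a class $J$ put $s_J(\rr)=\sum_{l\in J}\lambda_l(\rr)$. Let $\cT_N$ be the space of $N$-tuples of weights $(\rr'_1,\dots,\rr'_N)$ such that, for every class $J$ and every $l\in J$, the number
\begin{equation}\label{chi}
\chi'_l=\lambda_l(\rr'_i)/s_J(\rr'_i)
\end{equation}
does not depend on $i$. This space depends only on $N$ and the partition into classes. It contains $(\rr_1,\dots,\rr_N)$, for which we denote the numbers \eqref{chi} by $\chi_l$. For $\cV\subset\cT_N$, $Q\subset X$ and $\Lambda\in X$ set
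$$E(\cV,Q,\Lambda)=\bigcup_{(\rr'_i)\in\cV}\{x\in[0,1]^d: g_t^{\rr'_i}u(x)\Lambda\in Q\text{ for all }t\ge0,\ i\le N\}.$$

\begin{proposition}\label{special}
For every compact $Q\subset X$ and every $\varepsilon>0$ there are $N$ and a neighborhood $\cV$ of $(\rr_1,\dots,\rr_N)$ in $\cT_N$ such that $E(\cV,Q,\Lambda)$ has upper box dimension at most $\varepsilon$ for all $\Lambda\in X$.
\end{proposition}

We will refine a cover of this set one class of coordinates at a time. Given a class $J$, regard $\RR^J$ as a subspace of $\RR^d$ and put
$$a_t^{(i)}=g^{\rr_i}_{t/s_J(\rr_i)},\qquad\delta=\diag(e^{\chi_l})_{l\in J}.$$
All these flows act on $\RR^J$ in the same way:
\begin{equation}\label{same}
a^{(i)}_tu(x)a^{(i)}_{-t}=u(\delta^tx)\qquad(x\in\RR^J).
\end{equation}

\begin{proposition}\label{slice}
Let $J$ be a class, $Q\subset X$ a compact set and $h>0$. There is $N$ such that for all integers $t\ge N$ and all $y_1,\dots,y_N\in X$, the set
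\begin{equation}\label{Sigma}
\{x\in[0,1]^J:a^{(i)}_su(x)y_i\in Q\text{ for all }0\le s\le t,\ i\le N\}
\end{equation}
can be covered by at most $e^{ht}$ translates of $\delta^{-t}[0,1]^J$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{special}, assuming Proposition \ref{slice}]
Choose $C_0$ such that all $s_J(\rr_i)$ and all $\chi_l$ lie in $(C_0^{-1},C_0)$, and put $h=\varepsilon/(4dC_0^3)$. Let $A_1$ be a compact symmetric neighborhood of the identity in the diagonal subgroup of $G$, and let $Q'=A_1u([-1,0]^d)A_1Q$.

Apply Proposition \ref{slice} repeatedly to tails of the sequence. We obtain consecutive finite blocks of indices $I_1,\dots,I_{d^2}$, with union $\{1,\dots,N\}$, and an integer $t$ with $e^{ht}\ge2^d$, such that its conclusion holds for $Q'$, $h$ and $t$, for every class, with $i$ ranging over any one block.

For $J\ne J'$ the sequence $\log(s_J(\rr_i)/s_{J'}(\rr_i))$ is strictly monotone, so the intervals it spans on the different blocks are disjoint. Choose $\theta>0$ such that all gaps between these intervals exceed $4\theta$. Let $z=(z_J)$ be any vector of positive numbers indexed by the classes. Each number $\log(z_J/z_{J'})$ is within $2\theta$ of at most one of the corresponding intervals. There are fewer than $d^2$ pairs of classes, so for some block $I$ this happens for no pair. The numbers $z_J/s_J(\rr_i)$ are then ordered in the same way for all $i\in I$. If $J$ gives the smallest one, then
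\begin{equation}\label{lag}
\frac{z_J}{s_J(\rr'_i)}\le e^{-\theta}\frac{z_{J'}}{s_{J'}(\rr'_i)}\qquad(i\in I,\ J'\ne J)
\end{equation}
for all $(\rr'_i)$ in a neighborhood $\cV$ that does not depend on $z$. Shrink $\cV$ so that, on it, the bounds involving $C_0$ persist, $|\chi'_l-\chi_l|t\le\log2$, and
$$g^{\rr_i}_{s/s_J(\rr_i)}\in A_1\,g^{\rr'_i}_{s/s_J(\rr'_i)}\qquad\text{for all $J$, $i\le N$ and }0\le s\le t.$$

Let $R$ be large. For $(\rr'_i)\in\cV$ let $E'$ be the set of $x\in[0,1]^d$ such that $g_\tau^{\rr'_i}u(x)\Lambda\in A_1Q$ for $0\le\tau\le2C_0^3R$ and $i\le N$. Taking a net in $\cV$ whose mesh is a small multiple of $1/R$, we cover $E(\cV,Q,\Lambda)$ by $R^{O(1)}$ sets $E'$. Fix one of them.

A \emph{$z$-box} is a translate of $\prod_J\prod_{l\in J}[0,e^{-\chi'_lz_J}]$. Start with all $z_J$ equal to a constant $z_0$ satisfying $z_0+t\le e^\theta z_0$. At each step choose $I$ and $J$ as in \eqref{lag}, and replace $z_J$ by $z_J+t$. Stop as soon as $\min z_J\ge R$. By \eqref{lag}, at each step
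\begin{equation}\label{lag2}
(z_J+t)/s_J(\rr'_i)\le z_{J'}/s_{J'}(\rr'_i)\qquad(i\in I,\ J'\ne J).
\end{equation}
Hence $\max z_J\le C_0^2\min z_J\le2C_0^2R$ throughout.

Consider one step, and a $z$-box with lower corner $x^0$. Put $y_i=g^{\rr'_i}_{z_J/s_J(\rr'_i)}u(x^0)\Lambda$. For $x$ in the box let $\tilde x=(e^{\chi'_lz_J}(x_l-x^0_l))_{l\in J}\in[0,1]^J$. By \eqref{lag2}, for $i\in I$ and $0\le s\le t$,
$$g^{\rr'_i}_{(z_J+s)/s_J(\rr'_i)}u(x)\Lambda\in u([0,1]^d)\,g^{\rr'_i}_{s/s_J(\rr'_i)}u(\tilde x)y_i.$$
So $x\in E'$ implies $a_s^{(i)}u(\tilde x)y_i\in Q'$. By the choice of the blocks, the part of $E'$ in our box is covered by $2^de^{ht}\le e^{2ht}$ boxes of the next shape.

At the end $E'$ is covered by $O(\exp(4dC_0^2hR))$ boxes with sides at most $e^{-R/C_0}$, uniformly in $(\rr'_i)$. The upper box dimension is therefore at most $4dC_0^3h=\varepsilon$.
\end{proof}

\section{Proof of Proposition \ref{slice}}\label{S:4}
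Suppose that the proposition fails for some $J$, $Q$ and $h$. Put $\chi=\min_{l\in J}\chi_l$. Implied constants, and constants denoted by $C$, may depend on the data fixed along the way. They never depend on the indices $i,j$ of the rays or on the times $k,m$.

\subsection{A stationary tree}
Let $D=\ZZ^J\cap\delta[0,1]^J$ and $\hat Q=u([-1,0]^J)Q$. Consider the compact space $(D\times\hat Q^\NN)^\ZZ$ with the left shift $T$. For a point $\omega=(e_k,(z_{k,i})_{i\in\NN})_{k\in\ZZ}$ define
$$\xi(\omega)=\sum_{k\ge1}\delta^{-k}e_k,\qquad y_i(\omega)=u(\xi(\omega))z_{0,i}.$$
Let $\Omega$ be the closed invariant set of those $\omega$ such that, for all $k$ and $i$,
$$z_{k,i}=u(e_k)a_1^{(i)}z_{k-1,i},\qquad\xi(T^k\omega)\in[0,1]^J,\qquad a^{(i)}_{[0,1]}y_i(T^k\omega)\subset Q.$$
On $\Omega$ we have $y_i(T\omega)=a_1^{(i)}y_i(\omega)$ by \eqref{same}. In particular the whole $a^{(i)}$-orbit of $y_i(\omega)$ lies in $Q$.

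For $k\ge0$ let $\cF_k$ be the $\sigma$-algebra generated by the coordinates of index at most $-k$. These $\sigma$-algebras decrease. We call the atoms of $\cF_k$ the \emph{$k$-atoms}.

\begin{lemma}\label{process}
There is an ergodic $T$-invariant probability measure $\PP$ on $\Omega$ for which $\xi$ does not agree almost everywhere with an $\cF_0$-measurable function.
\end{lemma}

\begin{proof}
Define the digits of $x\in[0,1]^J$ by $\xi_0=x$, $e_k=\lfloor\delta\xi_{k-1}\rfloor$ and $\xi_k=\delta\xi_{k-1}-e_k$. Points with the same first $t$ digits lie in one translate of $\delta^{-t}[0,1]^J$. So for every $N$ there are $t\ge N$, lattices $y_1,\dots,y_N$, and a subset $\Sigma_N$ of \eqref{Sigma} consisting of more than $e^{ht}$ points with distinct strings $(e_1,\dots,e_t)$.

To $x\in\Sigma_N$ assign the sequence $\omega(x)$ that has these digits for $k\ge1$ and has
$$z_{k,i}=u(-\xi_k)a_k^{(i)}u(x)y_i\qquad(0\le k\le t,\ i\le N).$$
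Give all its other coordinates fixed values. Note that $z_{k,i}$ depends only on $e_1,\dots,e_k$. Let $\PP_N$ be the law of $T^k\omega(x)$, for $x$ uniform in $\Sigma_N$ and $k$ uniform in $\{0,\dots,t-1\}$. Any weak limit $\PP$ of the $\PP_N$ is invariant and supported on $\Omega$.

Let $\mathcal P$ be a finite $\cF_0$-measurable partition with $\PP$-null boundaries. Concavity of conditional entropy gives
$$H_{\PP_N}(e_1\mid\mathcal P)\ge\frac1t\sum_{k=0}^{t-1}H(e_{k+1}\mid e_1,\dots,e_k)=\frac1t\log|\Sigma_N|\ge h,$$
where the entropies in the sum refer to the uniform measure on $\Sigma_N$. Passing to the limit and refining $\mathcal P$, we get $H_\PP(e_1\mid\cF_0)\ge h$. Invariant sets belong to $\cF_0$ up to null sets, so the same inequality holds for some ergodic component. Replace $\PP$ by this component. By the chain rule, $H_\PP(e_1,\dots,e_m\mid\cF_0)\ge hm$.

On the other hand, a given value of $\xi$ is compatible with at most $(m+1)^d$ strings $(e_1,\dots,e_m)$ on $\Omega$. Indeed, in each coordinate there are at most two choices for the next digit. When there are two, one of them leaves remainder $0$, and all later digits are then $0$. Thus $\xi$ cannot be $\cF_0$-measurable.
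\end{proof}

For $\omega,\omega'$ in the same $k$-atom put
$$\Delta(\omega,\omega')=\sum_{m\in\ZZ}\delta^{-m}(e'_m-e_m)=\delta^k\big(\xi(T^{-k}\omega')-\xi(T^{-k}\omega)\big)\in\delta^k[-1,1]^J.$$
This is an additive cocycle, and the basic fact about it is that
\begin{equation}\label{move}
y_i(\omega')=u(\Delta(\omega,\omega'))\,y_i(\omega)\qquad\text{for all }i.
\end{equation}
Let $\PP^k_\omega$ be the conditional measure on the $k$-atom of $\omega$, and set
$$S_k(\omega)=\Delta(\omega,\supp\PP_\omega^k),\qquad S(\omega)=\bigcup_kS_k(\omega).$$
We discard null sets without further comment. Then $\omega\in\supp\PP^k_\omega\subset\supp\PP_\omega^{k+1}$ and $S_k(\omega)=\delta^kS_0(T^{-k}\omega)$. For $\omega,\omega'$ in a common atom,
\begin{equation}\label{translate}
S(\omega')=S(\omega)-\Delta(\omega,\omega').
\end{equation}

\subsection{Polynomials on the tree}
For a $\delta$-invariant subspace $P\subset\RR^J$ let $B_k=P\cap\delta^k[-1,1]^J$, and write $\|f\|_k=\sup_{B_k}|f|$. Expanding in monomials with respect to an eigenbasis of $P$, we see that polynomials of bounded degree satisfy, for $m\ge k$ and $x\in B_m$,
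\begin{gather}
\|f\|_m\ll e^{C(m-k)}\|f\|_k,\qquad\|f(x+\cdot)\|_m\asymp\|f\|_m,\label{P1}\\
\|f-f(0)\|_m\gg e^{\chi(m-k)}\|f-f(0)\|_k.\label{P2}
\end{gather}

\begin{lemma}\label{subspace}
There are a nonzero $\delta$-invariant subspace $P$ and an $\cF_0$-measurable function $\kappa>0$ with the following properties for almost every $\omega$. We have $S(\omega)\subset P$, and for all $k\ge0$ and all real polynomials $f$ on $P$ of degree at most $2d$,
\begin{equation}\label{spread}
\PP^k_\omega\big\{\omega':|f(\Delta(\omega,\omega'))|\ge\kappa(T^{-k}\omega)\|f\|_k\big\}\ge\kappa(T^{-k}\omega).
\end{equation}
\end{lemma}

\begin{proof}
Let $I_k(\omega)$ be the space of polynomials on $\RR^J$ of degree at most $2d$ that vanish on $S_k(\omega)$. These spaces decrease, so they stabilize at a space $I(\omega)$. As $S(T\omega)=\delta S(\omega)$, the law of $I(\omega)$ is a $\delta$-invariant measure on a union of Grassmannians. The action of $\delta$ on polynomials is diagonal with positive eigenvalues, so each of its orbits in a Grassmannian converges to a fixed point. By recurrence and ergodicity, $I(\omega)$ is almost surely equal to one $\delta$-invariant space $I$.

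The translations preserving $I$ form a Zariski closed subgroup of $\RR^J$, hence a subspace $P$, and $\delta P=P$. By \eqref{translate}, $S(\omega)\subset P$ almost surely. So $P\ne0$ by Lemma \ref{process}, and $I$ contains every polynomial of degree at most $2d$ vanishing on $P$. Conversely, the members of $I$ vanish at $0$, and hence on $P$.

Now $\PP(I_0=I)=\PP(I_k=I)\to1$, so $I_0=I$ almost surely. Let $\nu_\omega$ be the law of $\Delta(\omega,\cdot)$ under $\PP^0_\omega$, translated to have mean zero. It depends only on the $0$-atom of $\omega$ and is supported in $B_0$. No nonzero polynomial on $P$ of degree at most $2d$ vanishes on its support. By compactness,
$$\kappa_1(\omega)=\inf_{\|f\|_0=1}\int|f|\,d\nu_\omega>0,$$
and so $\nu_\omega\{|f|\ge\kappa_1\|f\|_0/2\}\ge\kappa_1/2$. By \eqref{P1}, a small constant multiple $\kappa$ of $\kappa_1$ satisfies \eqref{spread} for $k=0$. The general case follows by applying $T^{-k}$.
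\end{proof}

From now on $P$ is this subspace. Fix $\kappa_0\in(0,1)$ with $\PP(\kappa\ge\kappa_0)>1/2$. By the theorems of Birkhoff and Egorov, there is a set $\Omega_0$ with $\PP(\Omega_0)>1/2$ on which the frequency of the times $k\le m$ with $\kappa(T^{-k}\omega)\ge\kappa_0$ converges uniformly to $\PP(\kappa\ge\kappa_0)$.

Call a measurable set $E\subset\Omega$ \emph{$(m,\theta)$-thin} if for each $\omega\in E$ there is a real polynomial $f$ on $P$ of degree at most $2d$ such that $\|f\|_m\ge e^{\theta m}$ and
$$|f(\Delta(\omega,\omega'))|\le1\quad\text{for all $\omega'\in E$ in the $m$-atom of $\omega$.}$$

\begin{lemma}\label{thin}
For each $\theta>0$ there is $\eta>0$ such that every $(m,\theta)$-thin set $E$ satisfies $\PP(E\cap\Omega_0)\ll_\theta e^{-\eta m}$.
\end{lemma}

\begin{proof}
We may assume that $m$ is large, and work with the conditional measure on the $m$-atom of a point $\omega_0\in E$. Let $f$ be its polynomial. For $\omega$ in this atom put $f_\omega=f(\Delta(\omega_0,\omega)+\cdot)$. By \eqref{P1} there is $\theta'\in(0,1/2)$, depending on $\theta$, such that
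$$\|f_\omega\|_k\ge e^{\theta m/2}\qquad\text{for }(1-\theta')m\le k\le m.$$

Suppose that $k$ is in this range and that $\kappa(T^{-k}\omega)\ge\kappa_0$; call such a time \emph{active}. This condition is $\cF_k$-measurable. By \eqref{spread}, with $\PP^k_\omega$-probability at least $\kappa_0$ we have $|f_{\omega'}(0)|\ge\kappa_0\|f_\omega\|_k$. By \eqref{P1} and \eqref{P2} there is a constant integer $m_1$ such that $f_{\omega'}$ differs from $f_{\omega'}(0)$ by at most $\kappa_0\|f_\omega\|_k/2$ on $B_{k-m_1}$. The whole $(k-m_1)$-atom of such an $\omega'$ then misses $E$.

Reveal the atoms of $\omega$ successively, letting $k$ decrease through one residue class modulo $m_1$. At each active time, the conditional probability of passing to an atom that misses $E$ is at least $\kappa_0$. So the points of $E$ with at least $q$ active times in this class have measure at most $(1-\kappa_0)^q$. Every point of $\Omega_0$ has at least $\theta'm/2$ active times in our range, and hence at least $\theta'm/(2m_1)$ in some class. Summing over the classes proves the lemma.
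\end{proof}

\subsection{Two rays are rarely close}
For an $n\times n$ matrix $W$ put
$$\|W\|_k=\sup_{x\in B_k}\|u(x)Wu(-x)\|.$$
These norms are submultiplicative, and \eqref{P1} and \eqref{P2} apply to the quadratic polynomial $u(x)Wu(-x)$. Fix a basis of $P$ consisting of eigenvectors of $\delta$. For a member $b$ of this basis write $\delta b=e^{\chi_b}b$ and $E_b=u(b)-1$. Looking at the linear term of our polynomial, we get
\begin{equation}\label{bracket}
\|[E_b,W]\|\ll e^{-\chi_bk}\|W\|_k.
\end{equation}

\begin{lemma}\label{stabilizer}
There are $c,\eta>0$ with the following property. Let $U_{i,m}$ be the set of $\omega$ such that $y_i(\omega)$ is fixed by a unipotent $\beta\in G$ with $0<\|\beta-1\|_m\le e^{cm}$. Then $\PP(U_{i,m}\cap\Omega_0)\ll e^{-\eta m}$.
\end{lemma}

\begin{proof}
Let $\omega\in U_{i,m}$ and $W=\beta-1$. Applying $W$ to a bounded basis of $y_i(\omega)$, we find a nonzero vector $v=Wv^0\in y_i(\omega)$ with $\|v^0\|\ll1$.

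\smallskip\textbf{Case (I).} Let $\phi$ be the last coordinate function on $\RR^n$, so that $E_b=b\otimes\phi$ and $[E_b,W]=b\otimes\phi W-Wb\otimes\phi$. By \eqref{bracket} there is a real number $\zeta=O(e^{cm})$ with $\phi W=\zeta\phi+O(e^{(c-\chi)m})$. Iterating this and using $W^n=0$, we get $|\zeta|^n\ll e^{(nc-\chi)m}$. Hence
$$\|v\|\ll e^{cm},\qquad|\phi(v)|\ll e^{(c-\chi/n)m}.$$
Let $r_*>0$ be a lower bound for all entries of all $\rr_i$, and let $\tau=\chi m/(2n)$. Then $\|g^{\rr_i}_{-\tau}v\|\ll e^{cm-r_*\tau}$. The lattice $g^{\rr_i}_{-\tau}y_i(\omega)$ belongs to $Q$. So if $c<r_*\chi/(2n)$, the set $U_{i,m}$ is empty for large $m$, uniformly in $i$.

\smallskip\textbf{Case (II).} Put $\hgt_k(v)=\sup_{x\in B_k}\hgt(u(x)v)$. Each block $W_l$ is a nonzero multiple of the map $\det(v_l,\cdot)v_l$. Thus for $g\in\SL_2(\RR)$,
$$\|gv_l\|^2=\|v_l\|^2\,\frac{\|gW_lg^{-1}\|}{\|W_l\|}\ll\|W_l\|\,\|gW_lg^{-1}\|.$$
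It follows that $\hgt_m(v)\ll e^{dcm}$.

Let $\theta>0$ be small, and put $c'=\chi\theta/8$ and $c=c'/(2d)$. Fix $l$ such that $x_l$ does not vanish identically on $P$. By Lemma \ref{irrational}, almost surely every nonzero $v\in y_i(\omega)$ has $q_l\ne0$. The polynomial $f_v(x)=\hgt(u(x)v)^2$, of degree at most $2d$, is then nonconstant on $P$. By \eqref{P2}, $\hgt_k(v)>e^{c'k}$ for all large $k$. So for large $m$ we have $U_{i,m}\subset\bigcup_{k\ge m}V_k$, where $V_k$ is the set of $\omega$ for which some nonzero $v\in y_i(\omega)$ satisfies
\begin{equation}\label{lastk}
\hgt_k(v)\le e^{c'k},\qquad\hgt_{k+1}(v)>e^{c'(k+1)}.
\end{equation}
By Lemma \ref{thin} it suffices to show that, for large $k$, the set $V_k$ is $(k',\chi\theta/5)$-thin, where $k'=k+\lceil\theta k\rceil$.

Let $\omega,\omega'\in V_k$ lie in the same $k'$-atom, with vectors $v,v'$ as in \eqref{lastk}. Put $\Delta=\Delta(\omega,\omega')$ and $v''=u(-\Delta)v'\in y_i(\omega)$. By \eqref{P1}, $\hgt_k(v'')\ll e^{(c'+C\theta)k}$. The supremum on $B_k$ of a product of real polynomials of bounded degree is comparable to the product of their suprema. Therefore
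$$\hgt_k(v)\gg e^{\chi k}|q_l|\prod_{l'\ne l}\|v_{l'}\|,$$
and likewise for $v''$. Since $|\det(v_l,v''_l)|\le|q_l|\|v''_l\|+|q''_l|\|v_l\|$, we obtain
$$\prod_{l'}|\det(v_{l'},v''_{l'})|\ll e^{-\chi k}\hgt_k(v)\hgt_k(v'').$$
The left side is an integer, and the right side tends to zero if $\theta$ is small. So for large $k$ we have $v''=\alpha v$ with $\alpha\in K$. The norm of $\alpha$ has modulus $\hgt(v'')/\hgt(v)\gg e^{-c'k}$. As $v'=\alpha u(\Delta)v$, this gives $f_v(\Delta)\ll e^{4c'k}=e^{\chi\theta k/2}$. On the other hand, \eqref{lastk} gives $\|f_v-f_v(0)\|_{k+1}\gg1$, so $\|f_v\|_{k'}\gg e^{\chi\theta k}$ by \eqref{P2}. A suitable multiple of $f_v$ shows that $V_k$ is thin.
\end{proof}

Fix $\rho_0\in(0,1/4)$ so small that
\begin{equation}\label{rho0}
|\tr\big((g^{-1}g')^s\big)-n|<1/4\qquad\text{if }\|g-1\|,\|g'-1\|<\rho_0\text{ and }1\le s\le n.
\end{equation}
Given $i\ne j$, a \emph{link} at $\omega$ is an element $g\in G$ with $\|g-1\|<\rho_0$ and $y_j(\omega)=gy_i(\omega)$. The next lemma is the place where we use that the rays are different.

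\begin{lemma}\label{exact}
For $i\ne j$, almost surely no link commutes with $u(P)$.
\end{lemma}

\begin{proof}
Suppose otherwise. By recurrence, for a set of $\omega$ of positive measure there are such a link $g$ at $\omega$ and such links $g'$ at $T^t\omega$ for arbitrarily large $t$. Define $\beta$ by
\begin{equation}\label{beta}
g'\beta=a_t^{(j)}g\,a_{-t}^{(i)}.
\end{equation}
Then $\beta$ fixes $\Lambda=y_i(T^t\omega)$, and it commutes with $u(P)$ by \eqref{same}. Let $Y_i,Y_j$ be the generators of $a^{(i)},a^{(j)}$. They are distinct, since $\rr_i\ne\rr_j$.

\smallskip\textbf{Case (I).} By Lemma \ref{irrational}, almost surely the last coordinate $\phi$ is injective on $y_i(\omega)$. So for each real algebraic number $\zeta$ there is at most one endomorphism $\beta_\zeta(\omega)$ of this lattice with $\phi\beta_\zeta=\zeta\phi$. When it exists, $\beta_\zeta(T\omega)=a_1^{(i)}\beta_\zeta(\omega)a_{-1}^{(i)}$. Recurrence, applied to each matrix entry, shows that almost surely all the $\beta_\zeta(\omega)$ commute with $Y_i$.

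Since $\beta$ commutes with $E_b=b\otimes\phi$, there is $\zeta$ with $\beta b=\zeta b$ and $\phi\beta=\zeta\phi$. In particular $\beta$ commutes with $Y_i$. As $\phi(b)=0$, the number $\zeta$ is a multiple root of the characteristic polynomial of $\beta$. If $F\in\ZZ[x]$ is the minimal polynomial of $\zeta$, then $\phi F(\beta)=0$, so $F(\beta)=0$ because $\phi$ is injective on $\Lambda$. Thus the characteristic polynomial of $\beta$ is $F^q$ with $q\ge2$.

By regularity, $Y_i$ and $Y_j$ have the same eigenspaces. Let $V$ be one of them, and let $Y_j-Y_i$ act on it by the scalar $\gamma$. The diagonal blocks of \eqref{beta} corresponding to $V$ satisfy
$$g'_{VV}\,\beta|_V=e^{\gamma t}g_{VV}.$$
So all eigenvalues of $\beta|_V$ have modulus comparable to $e^{\gamma t}$. For large $t$, different values of $\gamma$ therefore give different eigenvalues of $\beta$. Each eigenvalue of $\beta$ has multiplicity $q$, so $q$ divides the multiplicity of each eigenvalue of $Y_j-Y_i$. This makes $\rr_i$ and $\rr_j$ resonant, a contradiction.

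\smallskip\textbf{Case (II).} Some block $\beta_l$ commutes with a nontrivial upper triangular unipotent matrix. Hence $\beta-1$ or $\beta+1$ maps $\Lambda$ into $\{q_l=0\}$, and $\beta=\pm1$ by Lemma \ref{irrational}. For large $t$, the diagonal entries of \eqref{beta} then contradict $Y_i\ne Y_j$.
\end{proof}

\begin{lemma}\label{apart}
There is $\eta>0$ such that, for all $i\ne j$ and $k\ge0$,
$$\PP\{\omega\in\Omega_0:\text{there is a link $g$ at $\omega$ with }\|g-1\|_k<\rho_0\}\ll e^{-2\eta k}.$$
\end{lemma}

\begin{proof}
By Lemma \ref{exact} and \eqref{P2}, almost surely every link satisfies $\|g-1\|_m\to\infty$. So it suffices to bound, exponentially in $m$, the measure of the set of $\omega\in\Omega_0$ that have a link with
\begin{equation}\label{lastm}
\|g-1\|_m<2\rho_0\le\|g-1\|_{m+1}.
\end{equation}
By Lemma \ref{stabilizer} we may remove $U_{i,m}$. Let $V_m$ be the remaining set, and put $m'=m+\lceil\theta m\rceil$ with $\theta>0$ small. We show that $V_m$ is $(m',\chi\theta/3)$-thin for large $m$. Lemma \ref{thin} then finishes the proof.

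Let $\omega,\omega'\in V_m$ lie in the same $m'$-atom, with links $g,g'$ as in \eqref{lastm}. Put $\Delta=\Delta(\omega,\omega')$ and $g'(x)=u(-x)g'u(x)$. By \eqref{move}, the element $\beta=g^{-1}g'(\Delta)$ fixes $y_i(\omega)$. By \eqref{P1},
\begin{equation}\label{moderate}
\|g^{-1}\|_{m'}\ll e^{C\theta m},\qquad\|g'(x)\|_{m'}\ll e^{C\theta m}\quad(x\in B_{m'}).
\end{equation}

We claim that $\beta$ is unipotent. For $1\le s\le n$ put $\psi(x)=\tr\big((g^{-1}g'(x))^s\big)$. Its derivative along a basis vector $b$ of $P$ is
$$\partial_b\psi(x)=-s\tr\big([E_b,g'(x)]\,W\big),\qquad W=(g^{-1}g'(x))^{s-1}g^{-1}.$$
This trace is unchanged if we subtract from $W$ a matrix commuting with $E_b$, and $W$ is within $O(\|[E_b,W]\|)$ of such a matrix. Applying \eqref{bracket} to both factors and using \eqref{moderate}, we get
$$|\partial_b\psi(x)|\ll e^{-2\chi_bm'+C\theta m}\qquad(x\in B_{m'}).$$
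The $b$-coordinate of $\Delta$ is $O(e^{\chi_bm'})$. Hence $|\psi(\Delta)-\psi(0)|\ll e^{-\chi m+C\theta m}$. If $\theta$ is small and $m$ is large, this and \eqref{rho0} show that the integer $\tr\beta^s=\psi(\Delta)$ equals $n$. This holds for $s=1,\dots,n$, which proves the claim.

For small $\theta$ and large $m$, \eqref{moderate} also gives $\|\beta-1\|_m\le e^{cm}$. As $\omega\notin U_{i,m}$, we conclude that $\beta=1$. Therefore
$$\|u(\Delta)(g-1)u(-\Delta)\|=\|g'-1\|\le1.$$
On the other hand, $\|g-1\|<\rho_0$ and \eqref{lastm} imply, by \eqref{P2}, that $\|g-1\|_{m'}\gg e^{\chi\theta m}$. So one of the entries of $u(x)(g-1)u(-x)$ shows that $V_m$ is thin.
\end{proof}

\subsection{The drift}
Pass to a subsequence of the indices $i$ along which the laws of $(\omega,y_i(\omega))$ converge weakly to a measure $\mu=\int\delta_\omega\otimes\sigma_\omega\,d\PP(\omega)$ on $\Omega\times Q$. As $\rr_i\to\rr_\infty$, the measures $\sigma_\omega$ are supported on the compact invariant set
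$$Q_\infty=\{y:g_t^{\rr_\infty}y\in Q\text{ for all }t\in\RR\}.$$
All the laws have first marginal $\PP$. So for every continuous $F$ on $\Omega\times Q$,
\begin{equation}\label{weak}
F(\omega,y_i(\omega))\longrightarrow\int F(\omega,y)\,d\sigma_\omega(y)\qquad\text{weakly in }L^2(\PP).
\end{equation}

\begin{lemma}\label{limit}
\begin{enumerate}
\item For almost every $\omega\in\Omega_0$ and all large $k$,
$$(\sigma_\omega\otimes\sigma_\omega)\{(y,gy):y\in X,\ \|g-1\|_k<\rho_0\}\le e^{-\eta k}.$$
\item There is a decreasing sequence of $\sigma$-algebras $\mathcal G_k$ on $\Omega\times X$ such that the conditional measure of $\mu$ given $\mathcal G_k$, at $(\omega,y)$, is the image of $\PP^k_\omega$ under $\omega'\mapsto(\omega',u(\Delta(\omega,\omega'))y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By \eqref{weak}, the measure $\int_{\Omega_0}\sigma_\omega\otimes\sigma_\omega\,d\PP$ is the weak limit of the images of $\PP|_{\Omega_0}$ under $(y_i,y_j)$, as first $j\to\infty$ and then $i\to\infty$. The set in question is open, so its measure is $O(e^{-2\eta k})$ by Lemma \ref{apart}. Now apply Markov's inequality and the Borel--Cantelli lemma.

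(2) Put $\pi_k(\omega,y)=u(-\delta^k\xi(T^{-k}\omega))y$, and let $\mathcal G_k$ be generated by $\cF_k$ and $\pi_k$. These $\sigma$-algebras decrease, because $\pi_{k+1}=u(-\delta^ke_{-k})\pi_k$. The function $\pi_k(\omega,y_i(\omega))=a^{(i)}_kz_{-k,i}$ is $\cF_k$-measurable. By \eqref{weak}, so is the conditional law of $\pi_k$ given $\omega$ under $\mu$. Thus $\pi_k$ and $\omega$ are conditionally independent given $\cF_k$, which is the assertion.
\end{proof}

\begin{proof}[Proof of Proposition \ref{slice}]
Let $\rho<\rho_0$ be as in Lemma \ref{nounip}, applied to $\rr_\infty$ and $Q_\infty$. We will contradict that lemma. Define
$$M(\omega,y)=\overline{u(S(\omega))y}.$$
By Lemma \ref{limit}(2), this is a nonempty compact subset of $Q_\infty$ for $\mu$-almost every $(\omega,y)$. By \eqref{translate} and the inclusion $S(\omega)\subset P$,
\begin{align}
M(\omega',u(\Delta(\omega,\omega'))y)&=M(\omega,y),\label{M1}\\
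M(\omega,vy)&=vM(\omega,y)\qquad\text{if $v\in G$ commutes with $u(P)$.}\label{M2}
\end{align}

\emph{Step 1: choice of $\omega$.} Let $C_1\ge1$ satisfy $\|W\|_{k+1}\le C_1\|W\|_k$ for all $k$ and $W$. Choose $C_2\ge2$ such that the unit ball of any $n^2$-dimensional normed space can be covered by $C_2$ sets of diameter at most $1/(2C_1)$. Fix $\kappa_*\in(0,1)$ with
\begin{equation}\label{kstar}
\PP(\kappa<\kappa_*)<\eta/\log C_2.
\end{equation}
By Lusin's theorem there is a compact set $L$ with $\mu(L)>1-\kappa_*/10$, disjoint from the null sets discarded so far, on which $M$ is continuous for the Hausdorff metric. Let $L'$ be the set of $(\omega,y)\in L$ such that
\begin{equation}\label{doob}
\PP^k_\omega\{\omega':(\omega',u(\Delta(\omega,\omega'))y)\notin L\}\le\kappa_*/3\qquad\text{for all }k.
\end{equation}
Lemma \ref{limit}(2) and Doob's maximal inequality give $\mu(L')>1/2$. So we can fix $\omega\in\Omega_0$ such that the fiber $L'_\omega$ has positive $\sigma_\omega$-measure, \eqref{spread} and Lemma \ref{limit}(1) hold at $\omega$, and the times $k$ with $\kappa(T^{-k}\omega)<\kappa_*$ have density $\PP(\kappa<\kappa_*)$.

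\smallskip\emph{Step 2: choice of two points.} We claim that for every $\varepsilon>0$ there are $k$, $y$ and $g\in G$ such that
\begin{equation}\label{pair}
y,\,gy\in L'_\omega,\quad\|g-1\|<\varepsilon,\quad\rho/C_1<\|g-1\|_k\le\rho,\quad\kappa(T^{-k}\omega)\ge\kappa_*.
\end{equation}
Choose $y_0\in X$ and a compact set $H\subset G$ such that $Hy_0\subset L'_\omega$, $\sigma_\omega(Hy_0)>0$, and $\|h_1h_2^{-1}-1\|<\varepsilon$ for all $h_1,h_2\in H$. Call $\|h_1h_2^{-1}-1\|_k$ the \emph{$k$-distance} from $h_1$ to $h_2$. Let $N_k$ be the least number of closed subsets of $H$ of $k$-diameter at most $\rho$ that cover $H$. By Lemma \ref{limit}(1) and the Cauchy--Schwarz inequality,
$$N_k\ge\sigma_\omega(Hy_0)^2e^{\eta k}\qquad\text{for large }k.$$

We always have $N_{k+1}\le C_2N_k$. Indeed, a set of $k$-diameter at most $\rho$ is a right translate of a subset of $\{g:\|g-1\|_k\le\rho\}$. This ball is covered by $C_2$ sets on which $\|g_1-g_2\|_k\le\rho/(2C_1)$, and on each of them
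$$\|g_1g_2^{-1}-1\|_{k+1}\le C_1\|g_1-g_2\|_k\|g_2^{-1}\|_k\le\rho.$$
If no $k$-distance in $H$ belongs to $(\rho/C_1,\rho]$, then we even have $N_{k+1}\le N_k$. Hence the times $k$ at which such a distance occurs have lower density at least $\eta/\log C_2$. By \eqref{kstar}, one of them satisfies $\kappa(T^{-k}\omega)\ge\kappa_*$. This proves the claim.

\smallskip\emph{Step 3: passage to the limit.} Given \eqref{pair}, apply \eqref{spread} to the entry of $u(x)(g-1)u(-x)$ with the largest supremum on $B_k$, and apply \eqref{doob} to $y$ and to $gy$. Since $2\kappa_*/3<\kappa_*$, there is $\omega'$ in the $k$-atom of $\omega$ with the following property. Writing
$$\Delta=\Delta(\omega,\omega'),\qquad y'=u(\Delta)y,\qquad v'=u(\Delta)gu(-\Delta),$$
we have
$$(\omega',y')\in L,\qquad(\omega',v'y')\in L,\qquad\frac{\kappa_*\rho}{nC_1}\le\|v'-1\|\le\rho.$$

Let $\varepsilon\to0$ along a sequence for which $(\omega',y',v')$ converges to a limit $(\omega_*,y_*,v)$. Then $0<\|v-1\|\le\rho$, and $v-1\in\cC$ by \eqref{cone}. It follows from \eqref{pair} that $k\to\infty$, and from \eqref{P1} that $\|v'\|_k\ll1$. So \eqref{bracket} shows that $v$ commutes with $u(P)$.

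By \eqref{M1} we have $M(\omega',y')=M(\omega,y)$ and $M(\omega',v'y')=M(\omega,gy)$. The Hausdorff distance between these two sets tends to zero, because $g\to1$ and $M$ is uniformly continuous on $L$. Using continuity once more, and then \eqref{M2}, we obtain
$$M(\omega_*,y_*)=M(\omega_*,vy_*)=vM(\omega_*,y_*).$$
This is a nonempty $v$-invariant subset of $Q_\infty$, contrary to the choice of $\rho$.
\end{proof}

\section{Proof of the main theorems}\label{S:5}
All three theorems follow from one dynamical statement, valid in both settings.

\begin{theorem}\label{dynamical}
For $\Lambda\in X$, let $Z(\Lambda)$ be the set of $x\in\RR^d$ for which there is an admissible sequence $(\rr_i)$ such that $\{g_t^{\rr_i}u(x)\Lambda:t\ge0,\ i\in\NN\}$ is bounded. Then $Z(\Lambda)$ has packing dimension zero.
\end{theorem}

\begin{proof}
Packing dimension is countably stable and is at most the upper box dimension. As $\Lambda$ is arbitrary, it is enough to consider those $x\in[0,1]^d$ whose trajectories lie in a fixed compact set $Q$.

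Let $\varepsilon>0$. For every $N$ and every partition of $\{1,\dots,d\}$, choose a countable base of the corresponding space $\cT_N$. Keep those members $\cV$ of these bases for which $E(\cV,Q,\Lambda)$ has upper box dimension at most $\varepsilon$. Given $x$, apply Proposition \ref{special} to a regular subsequence of its sequence of weights. It shows that $x$ belongs to one of these countably many sets $E(\cV,Q,\Lambda)$. So the packing dimension is at most $\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{alld}]
Work in (I) and put $Z=Z(\ZZ^n)$. Suppose that $c_\rr(x)\ge c$, where $0<c\le1$. Then for $t\ge0$ every nonzero vector
$$\big(e^{r_1t}(p_1+qx_1),\dots,e^{r_dt}(p_d+qx_d),e^{-t}q\big)$$
of $g_t^\rr u(x)\ZZ^n$ has a coordinate of modulus at least $c$. This is clear if $q=0$ or $|q|\ge e^t$, and otherwise it follows from the definition of $c_\rr(x)$. By Mahler's criterion, the trajectory lies in a compact set depending only on $c$. Therefore
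\begin{equation}\label{infzero}
\inf_ic_{\rr_i}(x)=0\qquad\text{for every $x\notin Z$ and every admissible }(\rr_i).
\end{equation}

If $d+1$ is prime, every sequence of distinct weights converging to a weight is admissible. So \eqref{infzero} gives the limit in Theorem \ref{main}. Each set $\{\rr:c_\rr(x)\ge1/k\}$ is then discrete, and hence countable.

For general $d$, let $x\notin Z$ and choose a maximal family $\mathcal R$ of pairwise nonresonant weights $\rr$ with $c_\rr(x)>0$. If $\mathcal R$ were uncountable, $c_\rr(x)$ would be bounded below by a positive constant on an uncountable subfamily. This subfamily would contain one of its own accumulation points, contrary to \eqref{infzero}. So $\mathcal R$ is countable.

Every other weight $\rr'$ with $c_{\rr'}(x)>0$ is resonant with some $\rr\in\mathcal R$. This means that $Y(\rr')\in\RR Y(\rr)+\mathfrak z$, where $\mathfrak z$ consists of the traceless diagonal matrices that are constant on the parts of a partition of $\{1,\dots,n\}$ into sets of size $q\ge p$. There are finitely many such spaces $\mathfrak z$, each of dimension at most $n/p-1$. Since the last entry of $Y(\rr')$ is $-1$, each pair $(\rr,\mathfrak z)$ confines $\rr'$ to an affine subspace of dimension at most $n/p-1$.
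\end{proof}

\begin{proof}[Proof of Theorem \ref{fields}]
Work in (II). Suppose that the forward $g^\rr$-trajectory of $u(x)\Lambda$ is bounded for uncountably many generic $\rr$. Then uncountably many of these trajectories lie in one compact set, and the corresponding set of weights contains one of its accumulation points. Hence $x\in Z(\Lambda)$. Taking $\Lambda=\cO_K^2$ proves the first assertion.

Now let $d=2$. Apart from the two that lie in a single factor, every nontrivial diagonal one parameter subgroup is conjugate under the finite Weyl group to some $\{g_t^\rr\}$. So for the upper bound it suffices to consider the lattices whose full $g^\rr$-orbit is bounded for uncountably many $\rr$.

Fix $\Lambda\in X$. For $g=\big(\left(\begin{smallmatrix}a_l&b_l\\c_l&d_l\end{smallmatrix}\right)\big)_{l=1,2}$ near the identity, the numbers $a_l$, $x_l=b_l/a_l$ and $x'_l=-c_l/d_l$ are smooth coordinates of $g\Lambda$. We have $g=hu(x)$ with $h$ lower triangular, and $g_t^\rr hg^\rr_{-t}$ is bounded for $t\ge0$. So if $g\Lambda$ is one of our lattices, then $x\in Z(\Lambda)$. The element $w$ equal to $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ in both factors reverses the flows. The same argument applied to $wg\Lambda$ gives $x'\in Z(w\Lambda)$.

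Thus our set is locally contained in $\RR^2\times Z(\Lambda)\times Z(w\Lambda)$, which has packing dimension at most $2$. The lower bound holds because the diagonal group has a compact orbit in $X$ \cite{PR}.
\end{proof}

\begin{remark}\label{example}
Let $d=3$ in (II), and let $x=(x_1,0,0)$ with $x_1\ne0$. The vector $v=((x_l,1))_l$ belongs to $u(x)\cO_K^2$. For every weight with $r_1=r_2+r_3$ and all $t\ge0$,
$$|x_1|\le\hgt(g_t^\rr v)\le1+|x_1|.$$
Any other nonzero vector $v'$ of this lattice either is an $\cO_K$-multiple of $v$, or satisfies $\hgt(g_t^\rr v)\hgt(g_t^\rr v')\ge\prod_l|\det(v_l,v'_l)|\ge1$. So no short vectors appear, and the trajectory is bounded. Thus a whole punctured line is $(K,\rr)$-badly approximable for a continuum of nongeneric weights.
\end{remark}

\end{document}
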